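# Special Lagrangian lifts of tropical hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every tropical hypersurface in $\mathbb R^n$, smooth or not, is a limit of rescaled amoebas of smooth embedded special Lagrangian submanifolds of $T^*T^n$. This holds in every dimension and for every flat metric. For a smooth tropical hypersurface, the special Lagrangians are homeomorphic to Matessi's piecewise linear lift and degenerate into special Lagrangian pairs of pants. Periodic tropical hypersurfaces give compact special Lagrangians in flat tori. The proof uses no gluing: we solve one obstacle problem on $\mathbb R^n$ and reflect the solution across its free boundary.

## 1. Introduction

Let $n\ge2$ and let $N\subset\mathbb R^n$ be any lattice of rank $n$. Put
$$X=\mathbb C^n/2iN,\qquad \zeta=x+iy,\qquad \omega=\sum dx_j\wedge dy_j,\qquad \Omega=d\zeta_1\wedge\dots\wedge d\zeta_n,$$
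with the Euclidean metric, and let $\mathrm{pr}(x,y)=x$. Thus $X\cong(\mathbb C^*)^n\cong T^*T^n$, and varying $N$ gives every flat metric on $T^n$. *Special Lagrangian* will mean calibrated by $\operatorname{Im}\Omega$, so that $\omega$ and $\operatorname{Re}\Omega$ restrict to zero.

A tropical polynomial is a function
$$\varphi=\max_{a\in A}\ell_a,\qquad \ell_a(x)=a\cdot x-\nu_a,$$
with $A\subset N$ finite. Its corner locus $V$ is a *tropical hypersurface*, with Newton polytope $P=\operatorname{conv}A$. It is *smooth* if the dual subdivision of $P$ is a unimodular triangulation. Up to normalization, Matessi's *PL lift* of $V$ is
$$\hat V=\{(x,\pm y)\in X:\ x\in V,\ y\in\partial\varphi(x)\},$$
where $\partial\varphi$ is the subdifferential. If $\dim P=1$, then $\hat V$ is already a union of flat special Lagrangian cylinders, so we assume $\dim P\geq 2$.

### Previous results

Matessi [M1, M2] proved that for smooth $V$ and $n\le3$, the set $\hat V$ is a Hausdorff limit of smooth Lagrangians homeomorphic to it. Hicks [H] constructed Lagrangian lifts of tropical hypersurfaces in all dimensions by surgery. Mikhalkin [Mi] and Mak–Ruddat [MR] constructed Lagrangian lifts of tropical curves.

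The SYZ picture asks for *special* Lagrangians. For $n=2$ these come from complex curves by hyperkähler rotation. For $n\ge3$, the best results I know are the following.

* Y. Li [L] constructed the special Lagrangian pair of pants, which lifts the standard tropical hyperplane. His stated long-term goal is to produce special Lagrangians by assembling such pieces along a tropical hypersurface.
* Chiu, Li and Lin [CLL] lifted locally planar tropical *curves* by gluing. They list tropical varieties of dimensions $2,\dots,n-1$ as an open direction.

### New results

We settle the hypersurface case of this existence problem.

**Theorem A.** Let $V\subset\mathbb R^n$ be any tropical hypersurface with $\dim P\ge2$. There are connected, properly embedded, real-analytic special Lagrangian submanifolds $L_t\subset X$ without boundary, for $t>0$, and a constant $C$, such that:

1. The Hausdorff distance between $\mathrm{pr}(L_t)$ and $tV$ is at most $C$.
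2. For $t\ge1$, the Hausdorff distance between $\{(x/t,y):(x,y)\in L_t\}$ and $\hat V$ is at most $Ct^{-1/2}$.

If $V$ is smooth, then moreover:

3. Every $L_t$ is homeomorphic to $\hat V$.
4. If $t_j\to\infty$ and $x_j\in\mathrm{pr}(L_{t_j})$, then a subsequence of $L_{t_j}-(x_j,0)$ converges to a translate of a model $Z_\sigma$, smoothly on compact sets and with multiplicity one. Here $\sigma$ is a simplex of the dual triangulation, of dimension $k\geq1$, and $Z_\sigma$ is the product of $\mathbb R^{n-k}$ with a $k$-dimensional special Lagrangian pair of pants (a circle if $k=1$).

Rescaling $x$ preserves the Lagrangian condition. So (2) and (3) also give Matessi's theorem in every dimension.

There is a compact version. For a symmetric matrix $M$ with eigenvalues $\lambda_j$, write $\Theta(M)=\sum\arctan\lambda_j$. Let $\Lambda\subset\mathbb R^n$ be a lattice and $S$ a positive definite symmetric matrix with $S\Lambda\subset N$ of finite index $d$. The flat torus
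$$Y(\Lambda,S)=\mathbb C^n/\{\lambda+i(S\lambda+2m):\lambda\in\Lambda,\ m\in N\}$$
is a quotient of $X$ and fibres over $\mathbb R^n/\Lambda$. It is the product $\mathbb R^n/\Lambda\times\mathbb R^n/2N$ when $S\Lambda\subset2N$. A *tropical theta function* is a function $\varphi=\max_{a\in N}\ell_a$ with
$$\nu_a=\tfrac12a\cdot S^{-1}a+p(a),\qquad p:N/S\Lambda\to\mathbb R.\tag{1}$$
Its corner locus $V$ descends to a tropical hypersurface in $\mathbb R^n/\Lambda$.

**Theorem B.**

1. For every tropical theta function and all large $t$, there are connected, properly embedded special Lagrangians $L_t\subset X$ satisfying (1) and (2) of Theorem A. They descend to compact embedded special Lagrangians in $Y(t\Lambda,S/t)$.
2. Whenever $\Theta(S)<\pi/2$, the class $[y=Sx]-[y=-Sx]$ in $Y(\Lambda,S)$ contains a compact connected embedded special Lagrangian.

In both cases the compact manifold is homeomorphic to the double of $T^n$ minus $d$ disjoint open balls.

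Non-flat special Lagrangians in flat tori were previously obtained by gluing in small necks (see [Le]). Here that regime corresponds to $\Theta(S)$ near $\pi/2$, while the tropical regime is $\Theta(S)$ near $0$.

Both theorems follow from a non-perturbative result. From now on, $A$ is either a nonempty finite subset of $N$ or all of $N$. A *barrier* for $(A,\nu)$ is a quadratic polynomial $Q$ with
$$D^2Q>0,\qquad \Theta(D^2Q)\le\pi/2,\qquad Q\ge\ell_a\ \text{ for all }a\in A.$$
We call $(A,\nu)$ *admissible* if a barrier exists. This is automatic for finite $A$. For $A=N$ it forces $\nu$ to grow quadratically, so the maxima below are locally finite.

**Theorem C.** Let $(A,\nu)$ be admissible, with $\dim\operatorname{conv}A\ge2$. There is a $C^1$ convex function $u\ge\varphi$ with the following properties. Put
$$E_a=\{u=\ell_a\},\qquad A^+=\{a\in A:\operatorname{int}E_a\ne\emptyset\},\qquad W=\mathbb R^n\setminus\bigcup_{a\in A^+}E_a .$$

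* (a) The set $W$ is open and connected. On it, $u$ is real analytic and $\Theta(D^2u)=\pi/2$.
* (b) The set $L(A,\nu)=\{(x,\pm\nabla u(x)):x\in\overline W\}\subset X$ is the image of a proper analytic special Lagrangian immersion of the double of $\overline W$.
* (c) This immersion is an embedding if $A^+=N\cap\operatorname{conv}A$.
* (d) If $A$ is finite, $u$ is the only $C^1$ convex function such that $u-\varphi$ is nonnegative and bounded and $u$ is a smooth solution of $\Theta(D^2u)=\pi/2$ on $\{u>\varphi\}$.

We treat only flat ambient metrics and the phase of the PL lift. Tropical varieties of higher codimension are not addressed.

### Method and credit

The two-sheeted ansatz comes from Matessi, and is related to Hicks's surgery of two sections. Li used it for the pair of pants, along with reflection and minimal surface regularity. For $n=2$ our equation is $\det D^2u=1$, which is satisfied by normalized Ronkin functions of simple Harnack curves [PR, MiR]. This suggests treating $\varphi$ as an obstacle.

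The equation degenerates at the free boundary and at infinity. We remove both degeneracies with a form of the Lewy–Yuan rotation (compare [CSY], and [MS] for a different free boundary problem for this equation). After the rotation, both the obstacle and the set of supersolutions are convex. The classical device of averaging translates then gives a global Hessian bound. The blow-up argument at the free boundary is modelled on Caffarelli's [C].

## 2. A change of variables

Fix
$$\delta=\frac{\pi}{4n},\qquad \varepsilon=\tan\delta,\qquad \kappa=\tan\frac{\pi}{2n},$$
and let $\rho$ be the length of a shortest nonzero vector of $N$. We parametrize Lagrangians by $z=\varepsilon x+y$.

### The transform

For a closed proper convex function $f$, with Legendre transform $f^*$, put
$$f^\sharp=\left(\tfrac12|y|^2+\varepsilon f^*\right)^*.$$
We use the following facts from convex analysis [RW, Chapters 11–12].

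**(T1)** The map $f\mapsto f^\sharp$ is an order isomorphism onto the convex functions with $1$-Lipschitz gradient. For constants $c$, we have $(f+c)^\sharp=f^\sharp+\varepsilon c$.

**(T2)** $y\in\partial f(x)$ if and only if $y=\nabla f^\sharp(\varepsilon x+y)$.

**(T3)** The transform of $\ell_a$ is $m_a(z)=a\cdot z-\frac12|a|^2-\varepsilon\nu_a$. If $f\ge\ell_a$, then $\{f^\sharp=m_a\}=a+\varepsilon\{f=\ell_a\}$.

In (T3), both sides are empty unless $f^*(a)=\nu_a$, and in that case both equal $a+\varepsilon\,\partial f^*(a)$.

### The operator

To a function $h$ we associate the map
$$\Phi(z)=x(z)+iy(z)=\frac{z-\nabla h(z)}{\varepsilon}+i\nabla h(z).$$
By (T2), $\Phi$ parametrizes the graph of $\partial f$ when $h=f^\sharp$. Define
$$\theta(\mu)=\arg(1-\mu+i\varepsilon\mu)=\operatorname{arccot}\frac{1-(1+\varepsilon^2)\mu}{\varepsilon}-\delta,$$
where $\operatorname{arccot}$ takes values in $(0,\pi)$. The second formula follows on multiplying by $1+i\varepsilon$. The function $\theta$ is analytic, with $\theta'>0$, and
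$$\theta(0)=0,\qquad\theta(1)=\frac\pi2,\qquad \theta\Big(\frac{\lambda}{\lambda+\varepsilon}\Big)=\arctan\lambda\quad(\lambda\ge0).$$
For a symmetric matrix $M$ with eigenvalues $\mu_j$, put
$$F(M)=\sum\theta(\mu_j),\qquad \mathcal F=\{M:F(M)\le\pi/2\}.$$
Then
$$\Phi^*\Omega=e^{iF(D^2h)}\,d\mathrm{vol},\qquad F(D^2f^\sharp)=\Theta(D^2f).\tag{2}$$
Here $d\mathrm{vol}$ is the induced volume form, and the second identity holds at corresponding points where $f$ is smooth.

**(F1)** *The set $\mathcal F$ is closed and convex, and its interior is $\{F<\pi/2\}$. If $M\le M'\in\mathcal F$, then $M\in\mathcal F$.*

Only convexity needs comment. The affine map $M\mapsto\varepsilon^{-1}(I-(1+\varepsilon^2)M)$ takes $\mathcal F$ onto
$$\Big\{\sum\operatorname{arccot}\lambda_j\le\tfrac{3\pi}4\Big\}=\Big\{\Theta\ge(n-2)\tfrac\pi2+\tfrac\pi4\Big\}.$$
The set $\{\Theta\ge c\}$ is convex for $c\ge(n-2)\pi/2$. See Yuan [Y, Lemma 2.1], and Davis [D] for the passage from eigenvalues to matrices.

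**(F2)** *Every $M\in\mathcal F$ satisfies $M\le2I$. If also $M\ge0$, then $M\le I$, and $M<I$ when $\operatorname{rank}M\ge2$.*

For the first claim, each arccotangent above is at most $3\pi/4$, so $\mu_j\le(1+\varepsilon)/(1+\varepsilon^2)\le2$. The others follow from $\theta(0)=0$ and $\theta(1)=\pi/2$.

A continuous function $H$ on $\mathbb R^n$ is a *supersolution* if every $C^2$ function touching it from below has Hessian in $\mathcal F$ at the touching point.

**(F3)** *$H$ is a supersolution if and only if $H-|z|^2$ is concave and $D^2H\in\mathcal F$ almost everywhere. In particular, convex combinations of supersolutions are supersolutions.*

Necessity follows from (F2) and Alexandrov's theorem. Conversely, the singular part of the distributional Hessian of such an $H$ is nonpositive. By (F1), the mollifications of $H$ are classical supersolutions, and supersolutions are closed under locally uniform limits.

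**Lemma 1.** Suppose $h$ is $C^{1,1}$ on an open set, with $0\le D^2h\le I$ and $F(D^2h)=\pi/2$ almost everywhere. Then $h$ is real analytic. Each derivative of order at least two is bounded in terms of $n$, its order, and the distance to the boundary.

*Proof.* Let $\mathcal K$ be the compact set $\{0\le M\le I,\ F(M)=\pi/2\}$, and define
$$\tilde F(M)=\max_{M_0\in\mathcal K}DF(M_0)\cdot(M-M_0).$$
This operator is convex and uniformly elliptic. It vanishes on $\mathcal K$, because $\mathcal F$ is convex. So $\tilde F(D^2h)=0$ almost everywhere, and hence in the viscosity sense by Bony's maximum principle. The Evans–Krylov theorem [CC, Theorem 6.6] gives interior $C^{2,\alpha}$ estimates. Now apply Schauder theory and analytic regularity to $F(D^2h)=\pi/2$. ∎

## 3. The obstacle problem

Let $(A,\nu)$ be admissible. In this section $\operatorname{conv}A$ may have any dimension. Put $\psi=\max_am_a$ and define the *envelope*
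$$h=\inf\{H:\ H\text{ is a supersolution and }H\ge\psi\}.$$
The family is nonempty: by (2) and (T1), it contains $Q^\sharp$ for every barrier $Q$.

**Proposition 2.** The envelope is a $C^{1,1}$ supersolution with $0\le D^2h\le I$. On $\{h>\psi\}$ it is an analytic solution of $F(D^2h)=\pi/2$.

*Proof.* The function $h-|z|^2$ is a finite-valued infimum of concave functions, so $h$ is continuous. As an infimum of supersolutions, it is a supersolution [CIL, §4].

Fix $\xi\in\mathbb R^n$. By (F3), the function $\frac12(h(z+\xi)+h(z-\xi))$ is a supersolution. It lies above $\psi$ because $\psi$ is convex, so it lies above $h$. Therefore $h$ is convex. Being also semiconcave, $h$ is $C^{1,1}$, and (F2) gives $D^2h\le I$.

Suppose $h$ is twice differentiable at $z_0$, with $h(z_0)>\psi(z_0)$ and $F(D^2h(z_0))<\pi/2$. Then some quadratic supersolution $q$ touches $h$ strictly from above at $z_0$. For small $\eta>0$, replacing $h$ near $z_0$ by $\min(h,q-\eta)$ gives a smaller supersolution above $\psi$. This is impossible. So the equation holds almost everywhere on $\{h>\psi\}$, and Lemma 1 applies. ∎

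**Lemma 3.** Let $A$ be finite.

1. We have $0\le h-\psi\le C$, with $C$ independent of $\nu$.
2. Let $h'\geq\psi$ be a supersolution such that $h'-\psi$ is bounded and $h'$ is a smooth solution on $\{h'>\psi\}$. Then $h'=h$.
3. Suppose $\nu^j_a\to\nu_a\in\mathbb R\cup\{+\infty\}$ for each $a\in A$, and $A'=\{a:\nu_a<\infty\}$ is nonempty. Then the envelopes of $(A,\nu^j)$ converge in $C^1_{\rm loc}$ to the envelope of $(A',\nu)$.

*Proof.* (1) Choose $\mu>0$ with $F(\mu I)<\pi/2$. If $\psi(z_0)=m_a(z_0)$, then
$$H(z)=m_a(z)+\frac\mu2|z-z_0|^2+\frac{(\operatorname{diam}A)^2}{2\mu}$$
is a supersolution above $\psi$. Evaluate it at $z_0$.

(2) By definition $h\le h'$. Take $H$ as in (1), and put $h_\tau=(1-\tau)h+\tau H\ge\psi$ for $0<\tau<1$. Then $h'-h_\tau\to-\infty$ at infinity.

Suppose $h'-h_\tau$ has a positive maximum, at $z_1$. Then $h'(z_1)>\psi(z_1)$, so $h'$ is a smooth solution near $z_1$. Up to a constant, $(h'-\tau H)/(1-\tau)$ touches $h$ from below at $z_1$. Hence
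$$D^2h'(z_1)\in(1-\tau)\mathcal F+\tau\mu I\subset\operatorname{int}\mathcal F,$$
contradicting the equation. Thus $h'\le h_\tau$. Let $\tau\to0$.

(3) The obstacles converge locally uniformly. By (1) and the Hessian bound, the envelopes are precompact in $C^1_{\rm loc}$. By (1) and Lemma 1, every limit satisfies the hypotheses of (2) for $(A',\nu)$. ∎

By (T1) and Proposition 2, we can **define $u$ by $u^\sharp=h$**. Then $\varphi\le u\le Q$ for every barrier $Q$, so $u$ is finite. By (T3), the contact sets are
$$K_a:=\{h=m_a\}=a+\varepsilon E_a .$$
They are closed and convex. On $K_a$ we have $\nabla h=a$. Since $\nabla h$ is $1$-Lipschitz,
$$\operatorname{dist}(K_a,K_b)\ge|a-b|\ge\rho\qquad(a\ne b).\tag{3}$$

The polynomial $\ell_a(x)+\frac\kappa2|x-x_0|^2+c$ is a barrier as soon as $c\ge(\ell_b-\ell_a)(x_0)+|a-b|^2/(2\kappa)$ for all $b\in A$. Consequently
$$u(x_0)\le\sup_{b\in A}\Big(\ell_b(x_0)+\frac{|a-b|^2}{2\kappa}\Big)\qquad\text{for all }x_0\in\mathbb R^n,\ a\in A.\tag{4}$$
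In particular, $u-\varphi$ is bounded when $A$ is finite. In all cases,
$$E_a\supset\Big\{x:\ (\ell_a-\ell_b)(x)\ge\frac{|a-b|^2}{2\kappa}\ \text{ for all }b\in A\Big\}.\tag{5}$$

## 4. Regularity away from the contact sets

Assume now that $\dim\operatorname{conv}A\ge2$, and put
$$U=\mathbb R^n\setminus\bigcup_{a\in A^+}K_a .$$
This set is open by (3). Contact sets with empty interior have measure zero. So Lemma 1 shows that $h$ is an analytic solution on all of $U$. The linearized operator $\mathcal L=F^{jk}(D^2h)\,\partial_j\partial_k$ is uniformly elliptic there.

**Lemma 4.** The set $U$ is nonempty and connected, and $D^2h<I$ on $U$. The map $z\mapsto x(z)$ is a homeomorphism of $\mathbb R^n$.

*Proof.* No $K_a$ contains a hyperplane. Otherwise, since $m_b\le m_a$ on $K_a$, every difference $b-a$ would be normal to that hyperplane.

The set $\mathbb R^n\setminus K_a$ is therefore a union of open half-spaces that are not all parallel. Two nonparallel half-spaces meet, so this set is connected. For $a\in A^+$, the collar $\{0<\operatorname{dist}(\cdot,K_a)<\rho/2\}$ is a continuous image of it, by moving points towards their nearest points in $K_a$. So the collar is connected, and it lies in $U$ by (3).

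Adjoin to each component of $U$ those $K_a$ whose collars it contains. The resulting sets are open and partition $\mathbb R^n$. Hence $U$ has exactly one component.

Differentiating the equation in a direction $e$ gives
$$\mathcal Lh_e=0,\qquad \mathcal Lh_{ee}=-D^2F(D^2h)[D^2h_e,D^2h_e]\le0 .$$
The inequality holds because the first equation says that $D^2h_e$ is tangent to the boundary of the convex set $\{F\le\pi/2\}$.

Suppose $h_{ee}$ vanishes at a point of $U$. By the strong maximum principle it vanishes on $U$, and hence almost everywhere on $\mathbb R^n$. Since $D^2h\geq0$, we get $D^2h\,e=0$ almost everywhere, so $h_e$ is a constant $c$. The inequality $h\ge m_a$ along a line in direction $e$ then forces $a\cdot e=c$ for every $a\in A$.

Thus $\operatorname{rank}D^2h\ge\dim\operatorname{conv}A\ge2$ on $U$, and (F2) gives $D^2h<I$.

The map $x(z)$ is surjective and proper, because $\partial u$ is nonempty and locally bounded. It is the gradient of a convex function, so its fibres are convex. Suppose it is constant on a nontrivial segment. Then $y=z-\varepsilon x$ is injective on that segment, so the segment meets each $K_a$ at most once. It therefore meets $U$. But on $U$ the matrix $Dx=(I-D^2h)/\varepsilon$ is invertible, a contradiction. ∎

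It follows that $\partial u$ is single valued, so $u\in C^1$. Also $x(K_a)=E_a$, and $x:U\to W$ is an analytic diffeomorphism. Together with (2), this proves Theorem C(a).

## 5. Reflection across the free boundary

Fix $a\in A^+$ and $z_0\in\partial K_a$. Write $K=K_a$ and $g=h-m_a$. Then $g$ is convex, nonnegative and $C^{1,1}$, with zero set $K$. By (3), $B_\rho(z_0)\setminus K\subset U$. In the next two proofs we use coordinates centred at $z_0$.

**Lemma 5.** The set $K$ has only one supporting hyperplane at $z_0$.

*Proof.* Choose $e$ with $-e\in\operatorname{int}K$, and put $f=e\cdot\nabla g$. For $z$ near $0$, convexity gives
$$0=g(z-e)\ge g(z)-f(z).$$
So near $0$ we have $f\ge0$, with $f>0$ and $\mathcal Lf=0$ off $K$. Also $f$ is Lipschitz and $f(0)=0$.

Suppose $K$ has two distinct outer unit normals at $0$. They are not opposite, because $K$ has interior. We may take them to be $(\cos\beta,\pm\sin\beta,0,\dots,0)$ with $0<\beta<\pi/2$. Let $(r,\vartheta)$ be polar coordinates in the first two variables, and let $z'$ denote the remaining variables. With $\eta=\sin(\beta/2)$, the sector $\{r>0,\ \cos\vartheta+\eta\ge0\}$ is disjoint from $K$.

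Put $b_\alpha=r^\alpha(\cos\vartheta+\eta)$. As $\alpha\to1$, the matrix $r^{2-\alpha}D^2b_\alpha$ converges uniformly to $\eta\,\tau\otimes\tau$, where $\tau$ is the unit angular vector. By uniform ellipticity, we can fix $\alpha\in(0,1)$ such that $\mathcal Lb_\alpha\ge cr^{\alpha-2}$ for some $c>0$. Let
$$b=b_\alpha-|z'|^2,\qquad O=\{0<r<r_0,\ b>0\}.$$
For small $r_0$, the set $O$ lies in a small neighbourhood of $0$, is disjoint from $K$, and satisfies $\mathcal Lb>0$.

On $\partial O$ we have $b=0$, except on the compact set $\{r=r_0,\ b\ge0\}$, where $f>0$. Thus $f\ge c'b$ on $\partial O$ for some $c'>0$. By the maximum principle the same holds in $O$. Along $\vartheta=0$, $z'=0$, this gives $f\ge c'r^\alpha$, contradicting the Lipschitz bound. ∎

**Lemma 6.** The submanifold $\Phi(U)\subset\mathbb C^n$ has area density $\frac12$ at $\Phi(z_0)$.

*Proof.* Let $\mathbf n$ be the outer unit normal to $K$ at $0$. As $r\to0$, the sets $K/r$ increase, and by Lemma 5 their union contains $\{z\cdot\mathbf n<0\}$.

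The functions $g_r(z)=r^{-2}g(rz)$ are precompact in $C^1_{\rm loc}$. Any limit $g_0$ is convex and vanishes on $\{z\cdot\mathbf n\le0\}$. A finite convex function that is constant on a line is constant on each parallel line. Hence $g_0$ depends only on $z\cdot\mathbf n$.

On $\{z\cdot\mathbf n>0\}$ the convergence is locally smooth by Lemma 1. There $\theta(g_0'')=\pi/2$, that is, $g_0''=1$. Therefore $g_0=\frac12(z\cdot\mathbf n)_+^2$.

It follows that on this half-space the maps $\Phi_r(z)=(\Phi(rz)-\Phi(0))/r$ converge locally smoothly to
$$\Phi_0(z)=\varepsilon^{-1}\big(z-(z\cdot\mathbf n)\mathbf n\big)+i(z\cdot\mathbf n)\mathbf n .$$
The map $\Phi_0$ parametrizes half of an $n$-plane. The $\Phi_r$ are uniformly bi-Lipschitz, since $z=\varepsilon\operatorname{Re}\Phi_r+\operatorname{Im}\Phi_r$. By the area formula and dominated convergence, the area of $\Phi_r(U/r)\cap B_1$ tends to half the volume of the unit $n$-ball. ∎

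We use the following consequence of Allard's theorem [S, §24] and elliptic regularity. Near a point of density one, a locally area-minimizing integral cycle in a flat manifold is an embedded analytic submanifold of multiplicity one.

*Proof of Theorem C(b).* Regard $\Phi$ and its complex conjugate $\overline\Phi$ as proper Lipschitz maps to $X$. Define the locally integral cycle
$$T=\Phi_\#[\mathbb R^n]-\overline\Phi_\#[\mathbb R^n].\tag{6}$$
The two maps agree on each $K_a$, since $a\equiv-a\pmod{2N}$. Therefore
$$T=\Phi_\#[U]-\overline\Phi_\#[U].$$
By (2), on $U$ we have $\Phi^*\Omega=i\,d\mathrm{vol}$ and $\overline\Phi^*\Omega=-i\,d\mathrm{vol}$. So both $\Phi_\#[U]$ and $-\overline\Phi_\#[U]$ are calibrated by $\operatorname{Im}\Omega$. Thus $T$ is calibrated and locally area minimizing [HL]. Its mass measure is the sum of the area measures of the two sheets, and its support is $L=L(A,\nu)$.

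Over $W$, the two sheets are analytic graphs. Any other point of $L$ is $\Phi(z_0)$ with $z_0\in\partial K_a$ and $a\in A^+$. Since $x(z)$ is a homeomorphism, only parameters near $z_0$ contribute to the density of $T$ at this point. By Lemma 6 the density is $\frac12+\frac12=1$. So $L$ is an embedded analytic submanifold near this point. It is special Lagrangian there by continuity.

The map $(x,\pm)\mapsto(x,\pm\nabla u(x))$ from the double of $\overline W$ to $L$ is continuous and proper. It identifies two distinct points only when $x\in W$ and $\nabla u(x)\in N$. Moreover,
$$\nabla u(x)=a\in A^+\quad\Longrightarrow\quad x\in E_a,\tag{7}$$
because such an $x$ minimizes the convex function $u-\ell_a$, whose minimum is zero. So there are no identifications near $\partial W$. The map is thus locally a homeomorphism onto analytic special Lagrangian submanifolds. These charts make it an immersion. ∎

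*Proof of Theorem C(c).* We have $\nabla u\in\operatorname{conv}A$ everywhere. This is trivial for $A=N$, and for finite $A$ it follows from the boundedness of $u-\varphi$. If $A^+=N\cap\operatorname{conv}A$, then (7) shows that $\nabla u\notin N$ on $W$. So the proper immersion is injective. ∎

*Proof of Theorem C(d).* We have shown that $u$ has the stated properties. Let $u'$ be another such function, and put $h'=(u')^\sharp$. By (T1) and Lemma 3(1), $h'-\psi$ is nonnegative and bounded. By (T2), (T3) and (2), $h'$ is a smooth solution on $\{h'>\psi\}$. On the complement, $D^2h'=0$ almost everywhere. So $h'$ is a supersolution by (F3), and $h'=h$ by Lemma 3(2). ∎

## 6. The tropical limit

Let $\varphi$ be a tropical polynomial or a tropical theta function. In the first case take $A=P\cap N$, and in the second take $A=N$. Put $\nu_a=\varphi^*(a)$. Then $\varphi=\max_a\ell_a$ still holds, and every set
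$$C_a=\{\varphi=\ell_a\}=\partial\varphi^*(a)$$
is nonempty. In the periodic case $\nu$ still has the form (1), because $\varphi-\frac12x\cdot Sx$ is $\Lambda$-periodic.

We use the heights
$$\nu^t_a=t'\nu_a+\tfrac12a\cdot\Sigma a,$$
with $t'$ and $\Sigma$ chosen as follows.

* In the polynomial case, $t'=t>0$ and $\Sigma=(2/\kappa)I$.
* In the periodic case, fix $s\ge1$ with $sS^{-1}\ge(2/\kappa)I$. For $t\ge s$, put $t'=t-s$ and $\Sigma=sS^{-1}$.

In the periodic case, $\nu^t_a=\frac t2a\cdot S^{-1}a+(t-s)p(a)$. This has the form (1) for $(t\Lambda,S/t)$, and it is admissible because $S/t\le\kappa I$. In both cases $|\nu^t_a-t\nu_a|$ is bounded independently of $a$ and $t$.

Define $L_t=L(A,\nu^t)$. We write $\ell^t_a,\varphi^t,V^t,u^t,E^t_a,W^t$ for the objects associated with $\nu^t$. Constants below are independent of $t$.

### Embeddedness

Let $x=t'x_a+\Sigma a+\xi$, where $x_a\in C_a$ and $|\xi|\le\rho/(2\kappa)$. For $b\ne a$,
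$$(\ell^t_a-\ell^t_b)(x)=t'(\ell_a-\ell_b)(x_a)+\tfrac12(a-b)\cdot\Sigma(a-b)+(a-b)\cdot\xi\ \ge\ \frac{|a-b|^2}{2\kappa}.$$
By (5),
$$E^t_a\supset t'C_a+\Sigma a+B_{\rho/(2\kappa)}(0).\tag{8}$$
Thus $A^+=A$. By Theorem C, $L_t$ is properly embedded. It is connected, being the double of the connected set $\overline{W^t}$ along its nonempty boundary.

### Proof of Theorem A(1), in both cases

There is a constant $\Delta$ such that
$$(\ell^t_a-\ell^t_b)(x)\ge\frac{|a-b|^2}{2\kappa}\qquad\text{whenever }\varphi^t(x)=\ell^t_a(x)\text{ and }|a-b|>\Delta.\tag{9}$$
In the polynomial case, take $\Delta=\operatorname{diam}P$.

In the periodic case, write $\|a\|^2=a\cdot S^{-1}a$ and $w=Sx/t$. Then
$$t^{-1}\ell^t_a(x)=\tfrac12\|w\|^2-\tfrac12\|a-w\|^2-(1-s/t)p(a).$$
Since $p$ is bounded, a maximizing $a$ is at bounded distance from $w$. So for $|a-b|$ large, the left side of (9) is at least $\frac t4\|a-b\|^2\ge|a-b|^2/(2\kappa)$. This proves (9).

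By (4) and (9), $0\le u^t-\varphi^t\le\Delta^2/(2\kappa)$. Put $\varphi_t(x)=t\varphi(x/t)$, which has heights $t\nu$ and corner locus $tV$. Then
$$|\varphi^t-\varphi_t|\le C,\qquad|u^t-\varphi_t|\le C.\tag{10}$$

Suppose $\operatorname{dist}(x,V^t)>\Delta/(2\kappa)$, and let $\ell^t_a$ be the maximal term at $x$. Then $(\ell^t_a-\ell^t_b)(x)\ge\Delta|a-b|/(2\kappa)$ for all $b$. By (5) and (9), $x$ and all nearby points lie in $E^t_a$. Conversely, $\varphi^t$ is affine on $\operatorname{int}E^t_a$. Hence
$$V^t\subset\mathrm{pr}(L_t)\subset\{x:\operatorname{dist}(x,V^t)\le\Delta/(2\kappa)\}.\tag{11}$$

It remains to compare $V^t$ with $tV$. Suppose one of $\varphi^t,\varphi_t$ is affine with slope $a$ on $B_R(x)$. By (10), every slope $b\in N$ active at $x$ for the other satisfies $|a-b|\le2C/R$. If $R>2C/\rho$, this forces $b=a$. So $V^t$ and $tV$ are at bounded Hausdorff distance. ∎

### Proof of Theorem A(2), in both cases

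We use the Brøndsted–Rockafellar argument. Let $f,g$ be convex with $|f-g|\le C$, let $y\in\partial f(x)$, and let $R>0$. The function
$$\xi\mapsto g(\xi)-y\cdot\xi+(2C/R)|\xi-x|$$
attains its minimum at a point $x'$ with $|x'-x|\le R$. At that point there is $y'\in\partial g(x')$ with $|y'-y|\le2C/R$.

Apply this with $R=\sqrt t$ to $u^t$ and $\varphi_t$, in both orders.

If we start with $x\in\mathrm{pr}(L_t)$ and $x'\notin tV$, then $y'$ is the slope of $\varphi_t$ near $x'$. Replace $x'$ by a nearest point of $tV$. The vector $y'$ is still a subgradient there, and by part (1) we have moved by at most $\sqrt t+C$.

If we start with $x\in tV$ and $x'\notin\mathrm{pr}(L_t)$, then $x'\in\operatorname{int}E^t_a$ and $y'=a$ for some $a$. Replace $x'$ by a nearest point of $\mathrm{pr}(L_t)$. This point lies in $\partial E^t_a$, where the gradient is still $a$. Again we have moved by at most $\sqrt t+C$.

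In either case $x$ changes by $O(\sqrt t)$ and $y$ by $O(1/\sqrt t)$. Now divide $x$ by $t$ and use the symmetry $y\mapsto-y$. ∎

### Proof of Theorem B

Take any admissible heights of the form (1), and put $G=(I+\varepsilon S^{-1})^{-1}$. Then
$$m_a(z)=\tfrac12z\cdot Gz-\tfrac12(a-Gz)\cdot G^{-1}(a-Gz)-\varepsilon p(a).$$
Since $G(S+\varepsilon I)=S$, the function $\psi-\frac12z\cdot Gz$ is periodic under $(S+\varepsilon I)\Lambda$. Supersolutions are preserved by translations and by adding affine functions. So $h-\frac12z\cdot Gz$ has the same periodicity. Consequently
$$\nabla u(x+\lambda)=\nabla u(x)+S\lambda,\qquad E_{a+S\lambda}=E_a+\lambda\qquad(\lambda\in\Lambda).\tag{12}$$
As $S\lambda\equiv-S\lambda\pmod{2N}$, both sheets of $L(N,\nu)$ descend to $Y(\Lambda,S)$.

Suppose $A^+=N$. Then the quotient is compact, connected and embedded. The sets $E_a$ are disjoint convex bodies, bounded because they lie in the cells of $\varphi$. They form $d$ orbits under $\Lambda$. So the quotient is the double of $T^n$ minus $d$ open balls. By (6) and the linear homotopy from $\nabla u$ to $Sx$, its homology class is $[y=Sx]-[y=-Sx]$.

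Applying this to $\nu^t$ proves part (1).

For part (2), take $p=0$. These heights are admissible because $\Theta(S)<\pi/2$. Now (12) holds for all $\lambda\in S^{-1}N$, so all the $E_a$ are translates of one another. If they had empty interior, $h$ would be a smooth solution on all of $\mathbb R^n$. At a maximum of the periodic function $h-\frac12z\cdot Gz$, we would get
$$\pi/2=F(D^2h)\le F(G)=\Theta(S)<\pi/2 .$$
Hence $A^+=N$, as required. ∎

## 7. Smooth tropical hypersurfaces

We return to the polynomial case and assume that $V$ is smooth. Every $a\in P\cap N$ is then a vertex of the triangulation, so every $C_a$ has interior.

### Proof of Theorem A(3)

Put $\hat V^+=\{(x,y)\in V\times\mathbb R^n:y\in\partial\varphi(x)\}$. A unimodular simplex injects into $\mathbb R^n/2N$, and there it meets its negative exactly in its vertices. So $\hat V$ is the double of $\hat V^+$ along $\bigcup_a\partial C_a\times\{a\}$.

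By Minty's theorem, the map
$$(x,y)\mapsto\varepsilon tx+(1+2\varepsilon/\kappa)y$$
is a homeomorphism from the graph of $\partial\varphi$ to $\mathbb R^n$. It takes $C_a\times\{a\}$ to
$$K'_a=\varepsilon tC_a+(1+2\varepsilon/\kappa)a .$$
Thus $\hat V$ is the double of $\mathbb R^n\setminus\bigcup\operatorname{int}K'_a$. On the other hand, $L_t$ is the double of $\mathbb R^n\setminus\bigcup\operatorname{int}K_a$, where $K_a=a+\varepsilon E^t_a$.

By (8), $K'_a\subset K_a$. Also $E^t_a\subset\{\varphi^t=\ell^t_a\}$. So $K'_a$ and $K_a$ have the same recession cone, namely $\{\xi:(b-a)\cdot\xi\le0\text{ for all }b\in A\}$. The closed $\rho/3$-neighbourhood $K''_a$ of $K_a$ has this recession cone too. By (3), the sets $K''_a$ are disjoint.

Fix a point of $\operatorname{int}K'_a$, and consider the rays from it. A ray in a recession direction stays in $\operatorname{int}K'_a$. Every other ray leaves $K'_a,K_a,K''_a$ at finite distances $r'\le r<r''$, which depend continuously on its direction. On each such ray, map $[r',r'']$ affinely onto $[r,r'']$.

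This gives a homeomorphism
$$K''_a\setminus\operatorname{int}K'_a\to K''_a\setminus\operatorname{int}K_a$$
which fixes $\partial K''_a$ and takes $\partial K'_a$ to $\partial K_a$. Extend these maps by the identity and pass to the doubles. ∎

### The models

For a unimodular simplex $\sigma$ of dimension $k\ge1$, let $Z_\sigma$ be the cycle (6) associated with the vertices of $\sigma$ and zero heights. Other heights on these vertices give translates of $Z_\sigma$, since they are restrictions of affine functions.

If $k\ge2$, every contact set has interior by (5), so $Z_\sigma$ is embedded by Theorem C(c). By Theorem C(d), its potential is a linear function plus the solution of the same problem in the $k$-dimensional space parallel to $\sigma$. So $Z_\sigma$ is the product of $\mathbb R^{n-k}$ with a $k$-dimensional special Lagrangian. By part (3), that factor is homeomorphic to the PL lift of the standard tropical hyperplane, that is, to a pair of pants.

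If $\sigma=[a,b]$, the function $\max(\ell_a,\ell_b)^\sharp$ equals $m_a$ and $m_b$ on two half-spaces. On the slab between them, its Hessian is the orthogonal projection onto $\mathbb R(b-a)$. By Lemma 3(2), this function is the envelope. Since $b-a$ is primitive, $Z_\sigma$ is a flat cylinder $\mathbb R^{n-1}\times S^1$ of multiplicity one.

### Proof of Theorem A(4)

The translate $L_{t_j}-(x_j,0)$ is associated with the heights
$$\nu^j_a=\varphi^{t_j}(x_j)-\ell^{t_j}_a(x_j)\ge0 .$$
Pass to a subsequence along which these converge in $[0,\infty]$. Let $A'$ be the set of indices with finite limit. By (11), $A'$ has at least two elements.

For $a\in A'$, we have $(\varphi-\ell_a)(x_j/t_j)\to0$, because $\nu^t-t\nu$ is bounded. So the nonnegative polyhedral convex function $\sum_{a\in A'}(\varphi-\ell_a)$ has infimum zero. Such a function attains its infimum. Hence $A'$ lies in one cell of the triangulation, and is the vertex set of a simplex $\sigma$ of dimension at least one.

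By Lemma 3(3), the parametrizations $\Phi_j$ converge locally uniformly. They are uniformly Lipschitz. They are also uniformly proper, since their imaginary parts lie in $P$. Hence the cycles $T_j$ of (6) converge as currents to a translate of $Z_\sigma$.

All these cycles are calibrated, so their mass measures satisfy $\|T_j\|(\chi)=T_j(\chi\operatorname{Im}\Omega)$ for test functions $\chi$. The mass measures therefore converge. By the monotonicity formula, the supports converge locally in the Hausdorff sense. The limit is smooth and embedded with multiplicity one, so Allard's theorem and elliptic estimates give smooth convergence on compact sets. ∎
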